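\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nto}{\nrightarrow}
\newcommand{\conn}{\leftrightarrow}
\DeclareMathOperator{\Var}{Var}

\title{On approximately counting the independent sets of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hard-core model with activity $\lambda$ gives each independent set $I$ of a graph the weight $\lambda^{|I|}$. We show that its Glauber dynamics mixes in polynomial time on every planar graph, with no restriction on the degrees, for every fixed $0<\lambda\le 1$. In particular, the number of independent sets of a planar graph admits a fully polynomial randomized approximation scheme. The previously known range of activities was $\lambda\le 1/1443$. The mixing result extends to planar spin systems whose single-site conditional distributions are within total variation distance $1/2$ of one another. It rests on a separation theorem for site percolation with parameter $1/2$, which holds uniformly over all finite planar graphs.
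\end{abstract}

\maketitle

\section{Introduction}

\emph{The hard-core model with activity $\lambda>0$ on a finite graph $G$} is the probability measure on the independent sets of $G$ which gives the set $I$ probability proportional to $\lambda^{|I|}$. Its normalizing constant $Z_G(\lambda)$ is the \emph{partition function}. At $\lambda=1$ the measure is uniform and $Z_G(1)$ counts the independent sets, or equivalently the vertex covers, of $G$. Computing this number exactly is \#P-complete even for planar graphs~\cite{V01}, so one seeks a \emph{fully polynomial randomized approximation scheme} (FPRAS). This is an algorithm which, given $G$ and $\eps>0$, runs in time polynomial in the size of $G$ and in $1/\eps$, and with probability at least $3/4$ returns the answer up to a factor $e^{\pm\eps}$.

On the class of all graphs of maximal degree $\Delta\ge3$ the problem has a threshold at $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta}$. Weitz~\cite{W06} gave an approximation scheme below the threshold, and there is none above it unless $\mathrm{NP}=\mathrm{RP}$~\cite{S10,SS14,GSV16}. For $\lambda=1$ the problem is thus tractable when $\Delta\le5$ and hard when $\Delta\ge 6$. Does planarity help? Goldberg, Jerrum and McQuillan~\cite{GJM15} proved that for $\lambda\ge312$ the problem remains hard on planar graphs, although $\log Z_G(\lambda)$ can be approximated. In the other direction, Hayes~\cite{H06} obtained an FPRAS on planar graphs for activities of order $1/\sqrt{\Delta}$. Guo and Zhang~\cite{GZ26} recently removed the dependence on the degree, obtaining an FPRAS on all planar graphs for $\lambda\le1/1443$. The unweighted counting problem lies in the gap between these results.

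We settle this problem by giving an FPRAS on all planar graphs for $0<\lambda\le1$ (Theorem~\ref{thm:hard-core}). The algorithm is the usual one based on Glauber dynamics.

One motivation is the work of Peled~\cite{P20}, who showed that large degrees do not destroy the subcritical phase of \emph{site} percolation in the plane. In a circle packing, only boundedly many disks are large at a given place and scale. These can be closed at a bounded cost, whatever their degrees, and the remaining disks are controlled by induction on the scale and the van den Berg--Kesten inequality. Since boundary conditions in the hard-core model propagate no further than site percolation with parameter $\lambda/(1+\lambda)$, this idea leads quickly to polynomial mixing for small $\lambda$. To reach $\lambda=1$ we need a degree-independent estimate at parameter exactly $1/2$, where the triangular lattice is critical and exponential decay is unavailable.

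That estimate is Theorem~\ref{thm:separation}. Informally, every planar graph has two sets of linear size which site percolation with parameter $1/2$ fails to connect with probability bounded below, provided that we may first delete a set which is itself disconnected, with probability bounded below, from a set of linear size.

\section{Results}

All graphs are finite and simple. We write $G-A$ for the graph obtained from $G$ by deleting the vertices of $A$.

\subsection{Independent sets}
A step of the \emph{Glauber dynamics} picks a uniformly random vertex and resamples its state from its conditional distribution given the states of all other vertices. The \emph{spectral gap} is the difference between the two largest eigenvalues of this Markov chain.

\begin{thm}\label{thm:hard-core}
There is an absolute constant $C$ such that for every $0<\lambda\le1$ and every planar graph on $n$ vertices, the Glauber dynamics of the hard-core model has spectral gap at least $1/(Cn^{C})$. For each rational $0<\lambda\le 1$ there is an FPRAS for $Z_G(\lambda)$ on planar graphs. In particular, there is an FPRAS for the number of independent sets of a planar graph.
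\end{thm}

\subsection{General spin systems}
A \emph{spin system} on $G=(V,E)$ is a probability measure of the form
\[
  \mu(\sigma)\propto\prod_{v\in V}\psi_v(\sigma_v)\prod_{uv\in E}\psi_{uv}(\sigma_u,\sigma_v),\qquad \sigma\in\Sigma^V,
\]
with $\Sigma$ finite and the functions $\psi_v,\psi_{uv}$ non-negative. Let $\Omega$ be the support of $\mu$. For $\sigma\in\Omega$ let $\mu_v^\sigma$ be the distribution of the spin at $v$, given that the other spins agree with $\sigma$. Call the system \emph{admissible} if
\begin{equation}\label{eq:admissible}
  d_{\mathrm{TV}}(\mu_v^\sigma,\mu_v^{\sigma'})\le\tfrac12\qquad\text{for all $v\in V$ and $\sigma,\sigma'\in\Omega$}.
\end{equation}

\begin{thm}\label{thm:spin}
There is an absolute constant $C$ such that for every admissible spin system on a planar graph with $n$ vertices, the Glauber dynamics on $\Omega$ has spectral gap at least $1/(Cn^C)$.
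\end{thm}

The \emph{two-spin system} with parameters $(\beta,\gamma,\lambda)$ has $\Sigma=\{0,1\}$. Each edge with both spins $0$ contributes a factor $\beta$, each edge with both spins $1$ a factor $\gamma$, and each vertex with spin $1$ a factor $\lambda$. The hard-core model is the case $\beta=1$, $\gamma=0$.

\begin{cor}\label{cor:two-spin}
Let $0\le\gamma\le1\le\beta$ and $0<\lambda\le1$ be rational. There is an FPRAS for the partition function of the two-spin system on planar graphs.
\end{cor}

In the antiferromagnetic case this extends the range $\lambda<1/1443$ of~\cite{GZ26}. It is shown there that if instead $\gamma<\beta<1$ then the problem is hard for every $\lambda>0$.

\subsection{Separation by site percolation}
In site percolation with parameter $p$ the vertices are independently \emph{open} with probability $p$ and otherwise \emph{closed}. Except in Section~\ref{sec:small p}, we always take $p=1/2$.

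For sets of vertices $S,T$, let $S\to T$ be the event that there is a path from $S$ to $T$ whose vertices, \emph{except possibly the first}, are open. Paths of length zero are allowed, so the event is certain when $S\cap T\neq\emptyset$. Its complement is written $S\nto T$. We write $S\conn T$ if there is a path from $S$ to $T$ all of whose vertices are open.

\begin{thm}\label{thm:separation}
There is an absolute constant $c>0$ with the following property. Every planar graph $G=(V,E)$ on $n\ge1/c$ vertices has sets $A,W\subseteq V$ and $L,L'\subseteq V\setminus A$ such that
\[
  |W|,\ |A\cup L|,\ |A\cup L'|\ \ge\ cn
\]
and
\[
  \P(W\nto A\text{ in }G)\ge c,\qquad \P(L\nto L'\text{ in }G-A)\ge c.
\]
\end{thm}

The four sets are deterministic, and no symmetry or bound on the degrees is assumed. In the application to mixing, the theorem plays the role which Russo--Seymour--Welsh estimates play on lattices.

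\subsection{Sources of the method}
Section~\ref{sec:small p} derives the analogue of Theorem~\ref{thm:separation} for small $p$ directly from~\cite{P20}. The proof for $p=1/2$ resembles that work in two respects: an influential vertex is closed at a cost independent of its degree, and the van den Berg--Kesten inequality takes the place of path counting. The influential vertex is here located by the percolation process itself instead of by a circle packing.

The device of cutting a well-connected boundary arc into many well-connected arcs, so as to obtain alternating open and closed paths, is taken from Glazman, Harel and Zelesko~\cite{GHZ25}. They used it to prove that site percolation with $p\le1/2$ on a planar graph has zero or infinitely many infinite clusters. The passage from percolation to spin systems is the disagreement coupling of van den Berg and Maes~\cite{BM94}; see~\cite{BS94} for the hard-core model. Polynomial mixing is then obtained by losing a constant factor per scale, as in the work of Lubetzky and Sly~\cite{LS12} on the critical Ising model. The new ingredient is Theorem~\ref{thm:separation}.

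\section{Percolation with a small parameter}\label{sec:small p}

This section illustrates separation in an easy case. The later proofs do not depend on it. We use the following result, in which distances are measured in the $\ell_\infty$ norm of the plane.

\begin{thm}[Peled {\cite[Theorem 2.1]{P20}}]\label{thm:Peled}
There is $0<p<1$ with the following property. Consider site percolation with parameter $p$ on the tangency graph of a circle packing whose disks have diameter at most $D$. For each $r>0$, a given disk is joined by an open path to a disk at distance at least $r$ from it with probability at most $e^{-r/D}$.
\end{thm}

\begin{prop}\label{prop:small p}
For this value of $p$ there is $c>0$ such that every planar graph on $n\ge1/c$ vertices has sets $S,T$ of size at least $cn$ with $\P(S\nto T)\ge c$.
\end{prop}

\begin{proof}
Represent the graph by a circle packing, using Koebe's theorem~\cite{K36}. As in~\cite{HP11}, take a smallest axis-parallel closed square containing at least $n/1000$ centers, and rescale so that it is $[-1,1]^2$. A unit square contains fewer than $n/1000$ centers, so more than $n/2$ centers lie outside $[-11,11]^2$.

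Let $B=[-10,10]^2$. By comparing areas, for $j\ge0$ at most $C_04^j$ disks of diameter greater than $2^{-j}$ meet $B$, where $C_0$ is absolute. Fix $j_0\ge1$ with $\sum_{j\ge j_0}C_04^{j+1}e^{-2^j}\le1/2$. Call a disk \emph{large} if it meets $B$ and has diameter greater than $2^{-j_0}$. Among the disks which are not large, let $S$ consist of those centered in $[-1,1]^2$ and $T$ of those centered outside $[-11,11]^2$.

All large disks are closed with probability bounded below. If this happens and $S\to T$, then there is an open path of disks which meet $B$, are not large, and lead from $[-2,2]^2$ to the outside of $[-9,9]^2$. A largest disk on this path has diameter in $(2^{-j-1},2^{-j}]$ for some $j\ge j_0$. It is joined to distance at least $1$ by open disks of diameter at most $2^{-j}$. By Theorem~\ref{thm:Peled} and the choice of $j_0$, such a disk exists with probability at most $1/2$, independently of the states of the large disks.
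\end{proof}

\section{Percolation with parameter $1/2$}\label{sec:half}

Here we prove Theorem~\ref{thm:separation}. We will grow a connected set $A$ until it becomes hard to disconnect from the bulk of the graph, and then work with arcs of its boundary. The first step shows that among sufficiently many arcs there are two which are connected with probability close to one, either to each other or to one fixed vertex. The second step converts such a connection into deterministic sets which are separated with probability bounded below.

\subsection{Ingredients}
Let $H$ be a plane graph with a distinguished vertex $a$, and set $R:=H-a$. Percolation takes place on $R$ unless stated otherwise. The neighbors of $a$ are called \emph{terminals}. They are cyclically ordered by the embedding. An \emph{arc} is a set of consecutive terminals, and $[x,y]$ is the clockwise arc from $x$ to $y$, endpoints included. We need two topological facts.

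\begin{enumerate}
\item[(P)] If $x_1,x_2,x_3,x_4$ are distinct terminals in cyclic order, then every connected subgraph of $R$ containing $x_1,x_3$ meets every connected subgraph of $R$ containing $x_2,x_4$.
\item[(D)] If moreover $H$ is a triangulation, then in every configuration either $[x_1,x_2]\conn[x_3,x_4]$ or a path of closed vertices joins $[x_2,x_3]$ to $[x_4,x_1]$.
\end{enumerate}
The first follows from the Jordan curve theorem. The second is the Hex lemma for the triangulated polygon $R$.

We also use two standard inequalities. By the Harris inequality~\cite{H60}, two increasing events, or two decreasing events, are positively correlated. By the van den Berg--Kesten inequality~\cite{BK85}, an increasing event of probability $\pi$ is witnessed by $s$ pairwise disjoint sets of open vertices with probability at most $\pi^s$.

For a set of vertices $S$, let $C(S)$ be the union of the open clusters meeting $S$, and let
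\[
  D(S):=\{v\colon v\to S\}.
\]
Thus $D(S)$ consists of $S$, $C(S)$ and the neighbors of $C(S)$, and its open vertices are exactly those of $C(S)$. An \emph{outcome of exploring $S$} specifies the set $X=D(S)$ and the states of its vertices. Whether a given outcome occurs depends only on the states in $X$. Hence, conditionally on the outcome, the states outside $X$ are independent and uniform.

\subsection{Finding a likely connection}

\begin{lemma}\label{lem:likely}
For every $0<\eps<1/2$ there is $\ell\ge4$ with the following property. Suppose that $H$ is a triangulation and that $\ell$ terminals are marked. Then there are disjoint arcs $I,J$ with marked endpoints such that
\begin{enumerate}
\item[(i)] $\P(I\conn J)\ge1-\eps$, or
\item[(ii)] some vertex $z$ of $R$ satisfies $\P(z\to I)\ge1-\eps$ and $\P(z\to J)\ge1-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (i) fails for all such pairs of arcs. Set
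\[
  t:=\lceil160/\eps^3\rceil,\qquad m:=8t,\qquad \rho:=\eps^2/120.
\]

\emph{Step 1: many crossing events nearly coincide.}
List the marked terminals clockwise, starting anywhere. Color each quadruple $x_1<x_2<x_3<x_4$ by the probability of $[x_1,x_2]\conn[x_3,x_4]$, rounded down to a multiple of $\rho^2/m^4$. By Ramsey's theorem, if $\ell$ is large enough then there are marked terminals $y_1<\dots<y_m$ all of whose quadruples have the same color.

Consider the crossing events of these quadruples. Each has probability less than $1-\eps$, since (i) fails. Each also has probability greater than $\eps$, by (D), the symmetry between open and closed, and the failure of (i). Changing one index of a quadruple by one changes one of its arcs by inclusion. The two events are then nested, so their symmetric difference has probability at most $\rho^2/m^4$. These moves connect all quadruples. Summing over a spanning tree of moves, we find that with probability at least $1-\rho^2$ either all the events occur or none does.

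Put $I_j:=[y_{2j-1},y_{2j}]$ for $1\le j\le4t$. Let $M$ be the event that $I_i\conn I_j$ for all $i\ne j$, and $N$ the event that $I_i\conn I_j$ for no $i\neq j$. We have shown that
\begin{equation}\label{eq:MN}
  \P(M\cup N)\ge1-\rho^2,\qquad \P(M)\ge\eps-\rho^2,\qquad \P(N)\ge\eps-\rho^2.
\end{equation}
Divide the arcs $I_j$ into four groups of $t$ consecutive arcs, with unions $U_1,U_2,U_3,U_4$.

\emph{Step 2: on $N$, the explorations of the groups touch.}
We claim that for $g\ne h$,
\begin{equation}\label{eq:touch}
  \P\big(N\cap\{D(U_g)\cap D(U_h)=\emptyset\}\big)\le\rho+\frac{2}{t\eps}.
\end{equation}
Let $Q_g$ be the event that $C(U_g)$ meets none of the other three groups. It is determined by the exploration of $U_g$, contains $N$ and is disjoint from $M$. So $\P(Q_g\setminus N)\le\rho^2$. Call an outcome of this exploration \emph{typical} if $N$ has conditional probability at least $1-\rho$ given it. By Markov's inequality, the outcomes in $Q_g$ which are not typical have total probability at most $\rho$.

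Fix a typical outcome and regard its set $X=D(U_g)$ as deterministic. The event $X\to U_h$ says that $X$ meets $D(U_h)$, and it depends only on the states outside $X$. Its probability $\pi$ is therefore the same with and without the conditioning. To prove~\eqref{eq:touch} it suffices to show that $1-\pi\le2/(t\eps)$. We may assume $\pi<1$, so that $X\cap U_h=\emptyset$.

Let $B$ be the event that two arcs of the group $U_h$ are joined by an open path in $R-X$. It depends only on the states outside $X$ and is disjoint from $N$. Since the outcome is typical, $\P(B)\le\rho$ for \emph{unconditioned} percolation, with which we work in the rest of this step. On $M\setminus B$, each arc $I_j$ of the group is joined to another such arc by an open path, and this path must visit $X$. Hence the number $Y$ of arcs $I_j\subseteq U_h$ with $X\to I_j$ satisfies $\E Y\ge t(\eps-2\rho)$.

On the other hand, $X\to I_j$ is witnessed by an open path in $R-X$ ending in $I_j$. Off $B$, the paths for different arcs are disjoint, so $X\to U_h$ has $Y$ disjoint witnesses. The van den Berg--Kesten inequality gives
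\[
  t(\eps-2\rho)\le\E Y\le t\rho+\sum_{s\ge1}\pi^s\le t\rho+\frac1{1-\pi}.
\]
As $3\rho\le\eps/2$, this yields $1-\pi\le2/(t\eps)$ and proves~\eqref{eq:touch}.

\emph{Step 3: they touch at a single vertex.}
Suppose that $N$ occurs, that $z\in D(U_1)\cap D(U_3)$ and that $z'\in D(U_2)\cap D(U_4)$. The four sets $C(U_g)$ are disjoint, so $z$ and $z'$ are closed. There is a connected subgraph on vertices of $\{z\}\cup C(U_1)\cup C(U_3)$ which meets $U_1$ and $U_3$. Likewise there is one on vertices of $\{z'\}\cup C(U_2)\cup C(U_4)$ which meets $U_2$ and $U_4$. By (P) they intersect, and this forces $z=z'$.

Let $N^*$ be the event that $N$ occurs and $\bigcap_{g=1}^4D(U_g)$ consists of exactly one vertex. By the last paragraph and~\eqref{eq:touch},
\[
  \P(Q_1\setminus N^*)\le\rho^2+2\rho+\frac4{t\eps}\le\frac{\eps^2}{20}.
\]
Also $\P(Q_1)\ge\P(N)\ge\eps/2$ by~\eqref{eq:MN}. So there is an outcome of exploring $U_1$, given which $N^*$ has probability at least $1-\theta$, where $\theta:=\eps/10$.

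\emph{Step 4: this vertex is nearly deterministic.}
Fix such an outcome and write $X=D(U_1)=\{z_1,\dots,z_r\}$. Let $F_i$ be the event that $z_i$ is joined to each of $U_2,U_3,U_4$ by a path whose other vertices are open and lie outside $X$. These events are increasing and depend only on the states outside $X$. Given the outcome and $N$, the sets $C(U_2),C(U_3),C(U_4)$ avoid $X$, so $F_i$ occurs exactly when $z_i\in\bigcap_gD(U_g)$. Thus exactly one of the $F_i$ occurs with probability at least $1-\theta$, and this holds also without the conditioning.

Let $j$ be minimal with $\P(F_1\cup\dots\cup F_j)\ge1/2$. Put $F^-:=\bigcup_{i<j}F_i$ and $F^+:=\bigcup_{i>j}F_i$. Then $\P(F^-\cup F_j)\ge1/2$ and $\P(F_j\cup F^+)\ge1/2-\theta\ge1/4$. By the Harris inequality,
\[
  \P(F^-\cup F_j)\,\P(F^+)\le\theta,\qquad \P(F^-)\,\P(F_j\cup F^+)\le\theta.
\]
Hence $\P(F^+)\le2\theta$, $\P(F^-)\le4\theta$ and $\P(F_j)\ge1-7\theta\ge1-\eps$. Alternative (ii) follows with $z=z_j$, $I=[y_{2t+1},y_{4t}]\supseteq U_2$ and $J=[y_{4t+1},y_{6t}]\supseteq U_3$.
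\end{proof}

\subsection{From a likely connection to separated sets}
Set $\eps_0:=72^{-9}$.

\begin{lemma}\label{lem:fences}
Let $z$ be a vertex of $R$ and set $R_0:=R-z$. Let $\alpha,I,\alpha',J$ be disjoint sets of terminals appearing in this cyclic order, where $I,J$ are arcs and $z\notin\alpha\cup\alpha'$. Suppose that $\P(z\to I)\ge1-\eps_0$ and $\P(z\to J)\ge1-\eps_0$. Then there are $L,L'\subseteq V(R_0)$ such that, with probability at least $1/2$, none of the events
\[
  L\to L',\qquad V(R_0)\setminus L\to\alpha,\qquad V(R_0)\setminus L'\to\alpha'
\]
occurs in $R_0$.
\end{lemma}

\begin{proof}
By reflection we may assume that $z\notin I$. We first find nine consecutive sub-arcs $I_1,\dots,I_9$ of $I$ with
\begin{equation}\label{eq:subarcs}
  \P(z\nto I_i)\le\tfrac1{36},\qquad 1\le i\le9.
\end{equation}
Scan $I$ from the side of $\alpha$, ending the current sub-arc as soon as it satisfies~\eqref{eq:subarcs}. By the Harris inequality, adding one terminal to a set $K$ decreases $\P(z\nto K)$ by a factor of at most $2$. So $\P(z\nto K)>1/72$ for every completed sub-arc $K$, and also for an unfinished one. If fewer than nine were completed, the Harris inequality would give $\P(z\nto I)>72^{-9}$, contrary to assumption.

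If $z\notin J$, construct $J_1,\dots,J_9$ in the same way, again starting from the side of $\alpha$. If $z\in J$, the arcs $J_i$ and all objects built from them are to be omitted below.

An \emph{arm} from an arc is a path in $R_0$ from that arc to a neighbor of $z$. Two arms together with $z$ form a connected subgraph of $R$. So (P) implies the following statement, and its analogue for the arcs $J_i$.
\begin{enumerate}
\item[($*$)] Let $i<h<j$ and take an arm from $I_i$ and an arm from $I_j$. Every connected subgraph of $R_0$ containing a terminal of $I_h$ and a terminal outside $I_i\cup\dots\cup I_j$ meets one of these arms.
\end{enumerate}

Let $F$ be the event that $I_i$ and $J_i$ have open arms for all odd $i$ and closed arms for all even $i$. By~\eqref{eq:subarcs} and the symmetry between open and closed, $\P(F)\ge1/2$. Explore the set $S:=I_3\cup I_7\cup J_3\cup J_7$ in the graph $R_0$. On $F$, applying ($*$) to the closed arms shows that $C(I_3)$ contains no terminal outside $I_2\cup I_3\cup I_4$, and similarly for $I_7,J_3,J_7$. Consequently, on $F$ the sets $C(I_3),C(I_7),C(J_3),C(J_7)$ are pairwise disjoint. Moreover, the open arms from the arcs
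\begin{equation}\label{eq:fence arcs}
  I_1,\ I_5,\ I_9,\ J_1,\ J_5,\ J_9
\end{equation}
avoid $C(S)$, and hence avoid $D(S)$.

Fix an outcome of the exploration given which $F$ has probability at least $1/2$, and let $X=D(S)$. In this outcome choose one open arm from each of $I_3,J_3,I_7,J_7$. Let $\Gamma$ be the union of the vertex sets of the arms from $I_3,J_3$, and $\Gamma'$ that of the arms from $I_7,J_7$. From now on $X$ is a deterministic set and $\Gamma,\Gamma'$ are deterministic disjoint subsets of it.

The event that all the arcs~\eqref{eq:fence arcs} have open arms avoiding $X$ depends only on the states outside $X$. It therefore has probability at least $1/2$ for unconditioned percolation. By symmetry, so does the event $F'$ that all these arcs have \emph{closed} arms avoiding $X$. We record two properties of paths in $R_0$.

\begin{enumerate}
\item[(a)] Every path from $\alpha$ to $\Gamma'\cup\alpha'$ meets $\Gamma$. Every path from $\alpha'$ to $\Gamma\cup\alpha$ meets $\Gamma'$.
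\item[(b)] On $F'$, every path from $\Gamma$ to $\alpha\cup\Gamma'$, and every path from $\Gamma'$ to $\alpha'$, contains a closed vertex outside $X$.
\end{enumerate}

For (a), note that $\Gamma\cup\{z\}$ is connected. It contains a terminal of $I_3$, and also a terminal of $J_3$ or the terminal $z\in J$. These two terminals separate $\alpha$ from $I_7\cup\alpha'\cup J_7$ in the cyclic order. A path from $\alpha$ to $\Gamma'$ can be prolonged within $\Gamma'$ to $I_7\cup J_7$, and $\Gamma'$ is disjoint from $\Gamma$. So the first assertion follows from (P), and the second is symmetric. For (b), prolong the path within $\Gamma\cup\Gamma'$ so that its ends in $\Gamma$ and $\Gamma'$ reach $I_3\cup J_3$ and $I_7\cup J_7$, respectively. By ($*$) the result meets one of the closed arms given by $F'$. These arms avoid $X$, so the meeting takes place on the original path.

Let $L$ consist of $\Gamma$ and the vertices joined to $\alpha$ by a path in $R_0-\Gamma$. Let $L'$ consist of $\Gamma'$ and the vertices joined to $\alpha'$ by a path in $R_0-\Gamma'$. Assume that $F'$ occurs.

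A path from $V(R_0)\setminus L$ to $\alpha$ must meet $\Gamma$, and by (b) it subsequently passes through a closed vertex. Thus $V(R_0)\setminus L\nto\alpha$. In the same way $V(R_0)\setminus L'\nto\alpha'$.

Finally, let $P$ be a path from $u\in L$ to $u'\in L'$. If $u\notin\Gamma$, prolong $P$ from $u$ to $\alpha$ avoiding $\Gamma$. If $u'\notin\Gamma'$, prolong it from $u'$ to $\alpha'$ avoiding $\Gamma'$. By (a), each added piece avoids both $\Gamma$ and $\Gamma'$, while the resulting walk meets both. So $P$ itself meets $\Gamma$ and $\Gamma'$, and by (b) it has a closed internal vertex. Thus $L\nto L'$.
\end{proof}

The two lemmas combine as follows.

\begin{prop}\label{prop:arcs}
There is an absolute constant $k$ with the following property. Let $H$ be a plane graph with a distinguished vertex $a$, and let $\alpha_1,\dots,\alpha_k$ be disjoint non-empty arcs. Then there are two of these arcs, $\alpha$ and $\alpha'$, and sets $L,L',W,W'\subseteq V(R)$ with
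\[
  |V(R)\setminus W|\le|L|+1,\qquad |V(R)\setminus W'|\le|L'|+1,
\]
such that each of $L\nto L'$, $W\nto\alpha$ and $W'\nto\alpha'$ has probability at least $1/4$.
\end{prop}

\begin{proof}
Let $\ell$ be given by Lemma~\ref{lem:likely} for $\eps=\eps_0$ and set $k:=2\ell$. Number the arcs in cyclic order. Add edges to make $H$ a triangulation. This preserves the cyclic order of the sets $\alpha_i$ and can only decrease the probabilities in the conclusion. Mark one terminal in each $\alpha_i$ with $i$ even, and let $I,J$ be given by Lemma~\ref{lem:likely}. Each of the two gaps between $I$ and $J$ is bounded by distinct marked terminals, so it contains a set $\alpha_i$ with $i$ odd. Let $\alpha,\alpha'$ be such sets, one from each gap.

In case (ii), apply Lemma~\ref{lem:fences} to $\alpha\setminus\{z\}$ and $\alpha'\setminus\{z\}$. Put $W:=V(R_0)\setminus L$ and $W':=V(R_0)\setminus L'$. With probability at least $1/4$ the event of that lemma holds and $z$ is closed. Since $z\notin L\cup W\cup W'$, the three disconnection events then hold in $R$.

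In case (i), split $a$ into two adjacent vertices $a$ and $z$, transferring to $z$ the edges from $a$ to $J$. The new graph is plane, and the single terminal $z$ occupies the place of $J$ in the cyclic order. In it, the event $z\to I$ is the old event $I\conn J$, the event $z\to\{z\}$ is certain, and $R_0$ is the old graph $R$. Apply Lemma~\ref{lem:fences} with $\{z\}$ in place of $J$, and define $W,W'$ as before.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:separation}}
Let $k$ be as in Proposition~\ref{prop:arcs} and set $c:=8^{-k}/2$, so that $n\ge1/c\ge16k$. Adding edges, we may assume that $G$ is connected.

Call $A\subseteq V$ \emph{screened} if $\P(W\nto A)\ge8^{-k}$ for some $W\subseteq V$ with $|W|\ge n/2$. The empty set is screened. Order the vertices so that every initial segment induces a connected graph. Let $A$ be the first initial segment which is not screened or has size at least $n/8$, and let $v$ be its last vertex. Then $A\setminus\{v\}$ is screened, by a set $W_0$, say. Put $W:=W_0\setminus\{v\}$. If $W_0\nto A\setminus\{v\}$ and $v$ is closed then $W\nto A$. By the Harris inequality,
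\[
  \P(W\nto A)\ge c,\qquad |W|\ge n/2-1\ge cn.
\]
If $|A|\ge n/8$, the theorem holds with $L=L'=\emptyset$. So suppose that $|A|<n/8$, in which case $A$ is not screened.

Contract $A$ to a vertex $a$ and discard loops and parallel edges. This gives a plane graph $H$ with $R=G-A$, whose terminals are the neighbors of $A$ outside $A$. Call a set of terminals $\alpha$ \emph{shielded} if there is $W_\alpha\subseteq V(R)$ with
\[
  |V(R)\setminus W_\alpha|\le\frac n{8k},\qquad \P(W_\alpha\nto\alpha\text{ in }R)\ge\frac14.
\]
The empty set is shielded. Scan the terminals once in cyclic order, ending the current arc as soon as it is not shielded. We claim that at least $k$ arcs are completed.

Suppose not. Every completed arc is a shielded set together with one more terminal, and the unfinished arc is shielded. So the terminals are covered by at most $k$ shielded sets $\alpha$ and a set $Y$ with $|Y|<k$. Let $W^*:=\big(\bigcap_\alpha W_\alpha\big)\setminus Y$. Then
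\[
  |W^*|\ge n-\frac n8-k\cdot\frac n{8k}-k\ge\frac n2.
\]
By the Harris inequality, with probability at least $4^{-k}2^{-k}$ all the events $W_\alpha\nto\alpha$ hold in $R$ and all vertices of $Y$ are closed. On this event $W^*\nto A$ in $G$, since a path to $A$ reaches a terminal within $R$ before it first enters $A$. Hence $A$ is screened, a contradiction.

Apply Proposition~\ref{prop:arcs} to $k$ completed arcs. It gives $L,L'\subseteq V\setminus A$ with $\P(L\nto L'\text{ in }G-A)\ge1/4$. The arcs $\alpha,\alpha'$ of the proposition are not shielded, so $|L|+1$ and $|L'|+1$ both exceed $n/(8k)$. Therefore $|L|,|L'|\ge n/(16k)\ge cn$. \qed

\section{Mixing and counting}

We now deduce Theorem~\ref{thm:spin}, Corollary~\ref{cor:two-spin} and Theorem~\ref{thm:hard-core}. Given a spin system $\mu$ on $G=(V,E)$, a set $S\subseteq V$ and $f\colon\Omega\to\mathbb R$, write
\[
  \Pi_Sf:=\E_\mu[f\mid\sigma_S],\qquad \cV_S(f):=\|f-\Pi_Sf\|^2,\qquad \cE(f):=\sum_{v\in V}\cV_{V\setminus\{v\}}(f),
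\]
with the norm of $L^2(\mu)$. Thus $\cV_S(f)$ is the expected conditional variance of $f$ given the spins in $S$. The transition operator of the Glauber dynamics is the average of the orthogonal projections $\Pi_{V\setminus\{v\}}$. Its spectrum is therefore non-negative, and its spectral gap is the infimum of $\cE(f)/(|V|\Var f)$ over non-constant $f$.

Conditioning an admissible system on a value of $\sigma_S$ of positive probability gives an admissible system on $G-S$, since its single-site conditional distributions are among those of the original system.

\subsection{A two-block inequality}
The next lemma is a standard consequence of the disagreement coupling~\cite{BM94}. We include the proof, as hard constraints are allowed.

\begin{lemma}\label{lem:two blocks}
Let $\mu$ be an admissible system on $G$, and let $S,T\subseteq V$ satisfy $\P(S\nto T)\ge b>0$. Then for every $f$,
\[
  \Var f\le\frac8{b^2}\big(\cV_S(f)+\cV_T(f)\big).
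\]
\end{lemma}

\begin{proof}
Take two values of $\sigma_S$ of positive probability. We couple the two conditioned measures by revealing spins one at a time. Initially the vertices of $S$ are revealed and are declared \emph{active}. While some unrevealed vertex has an active neighbor, pick such a vertex $v$. In each copy, the distribution of $\sigma_v$ given the revealed spins is a mixture of the distributions $\mu_v^\sigma$. By~\eqref{eq:admissible}, the two distributions are within total variation distance $1/2$. We may thus declare $v$ open or closed by a fresh fair coin, and sample its two spins so that they agree when $v$ is closed. Declare $v$ active if they disagree.

When this procedure stops, the two copies agree on all revealed neighbors of unrevealed vertices. The conditional distributions of the remaining spins are then equal, and we give these spins the same values in both copies. Toss independent coins for all vertices which have none. The coins form a site percolation with parameter $1/2$, and a disagreement in $T$ implies $S\to T$. So the two distributions of $\sigma_T$ are within total variation distance $1-b$.

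It follows that the operator $\Pi_T\Pi_S\Pi_T$ multiplies the oscillation $\max f-\min f$ by at most $1-b$. Its eigenvalues on functions of mean zero are therefore at most $1-b$. As it is self-adjoint, $\|\Pi_S\Pi_Tf\|^2\le(1-b)\|f\|^2$ for such functions. The identity
\[
  f=(f-\Pi_Sf)+\Pi_S(f-\Pi_Tf)+\Pi_S\Pi_Tf
\]
now gives $(1-\sqrt{1-b})\|f\|\le\cV_S(f)^{1/2}+\cV_T(f)^{1/2}$. The lemma follows since $1-\sqrt{1-b}\ge b/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spin}}
Let $\tau(n)\in[1,\infty]$ be minimal such that $\Var f\le\tau(n)\cE(f)$ for all admissible systems on planar graphs with at most $n$ vertices and all $f$. In particular $\tau(0)=1$. Applying this inequality conditionally on $\sigma_S$ and averaging, we get for an admissible system on a planar graph with $n$ vertices that
\begin{equation}\label{eq:conditional}
  \cV_S(f)\le\tau(n-|S|)\,\cE(f).
\end{equation}
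Lemma~\ref{lem:two blocks} applies with $S=V\setminus\{v\}$, $T=\{v\}$ and $b=1/2$. Together with~\eqref{eq:conditional} it shows that $\tau(n)\le64\,\tau(n-1)$, so $\tau(n)$ is finite.

Now let $n\ge1/c$, take $A,W,L,L'$ from Theorem~\ref{thm:separation} and set $K:=8/c^2$. Apply Lemma~\ref{lem:two blocks} first on $G$, and then on $G-A$ conditionally on $\sigma_A$, to obtain
\[
  \Var f\le K\big(\cV_W(f)+\cV_A(f)\big),\qquad
  \cV_A(f)\le K\big(\cV_{A\cup L}(f)+\cV_{A\cup L'}(f)\big).
\]
Each of $W$, $A\cup L$ and $A\cup L'$ has at least $cn$ vertices. By~\eqref{eq:conditional} and the monotonicity of $\tau$,
\[
  \tau(n)\le\max\big\{\tau(\lceil1/c\rceil),\ 3K^2\,\tau(\lfloor(1-c)n\rfloor)\big\}.
\]
Iterating $O(\log n)$ times bounds $\tau(n)$ by a fixed polynomial in $n$. The spectral gap is at least $1/(n\tau(n))$. \qed

\subsection{Proof of Corollary~\ref{cor:two-spin} and Theorem~\ref{thm:hard-core}}
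Let $0\le\gamma\le1\le\beta$ and $0<\lambda\le1$. If a vertex has $i$ neighbors of spin $0$ and $j$ neighbors of spin $1$, the conditional odds that it has spin $1$ are $\lambda\beta^{-i}\gamma^j\le1$, where $0^0=1$. The conditional probability of spin $1$ thus always lies in $[0,1/2]$, and the system is admissible. Theorem~\ref{thm:spin} gives the bound on the spectral gap, for the system and for all its conditionings.

Fix the parameters. A planar graph has at most $3n$ edges, so each configuration in the support has probability at least $e^{-O(n)}$. By the standard bound on the mixing time in terms of the spectral gap~\cite[Chapter 12]{LP17}, the dynamics comes within total variation distance $\delta$ of equilibrium in time polynomial in $n$ and $\log(1/\delta)$.

Counting now reduces to sampling in the usual way~\cite{JVV86}. Enumerate the vertices as $v_1,\dots,v_n$ and let
\[
  q_i:=\mu(\sigma_{v_i}=0\mid\sigma_{v_1}=\dots=\sigma_{v_{i-1}}=0)\ge\tfrac12.
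\]
The all-zero configuration has weight $\beta^{|E|}$, so the partition function equals $\beta^{|E|}/\prod_iq_i$. For $0<\eps<1$, polynomially many independent runs of the conditioned dynamics estimate $q_i$ within additive error $\eps/(10n)$, with failure probability at most $1/(4n)$. The resulting estimate of the partition function is correct up to a factor $e^{\pm\eps}$ with probability at least $3/4$. This proves the corollary, and Theorem~\ref{thm:hard-core} is the case $\beta=1$, $\gamma=0$. \qed

\section{Discussion and open questions}

\subsection{Larger activities}
The complexity of approximating $Z_G(\lambda)$ on planar graphs remains open for $1<\lambda<312$. Our proof stops at $\lambda=1$ because it uses the symmetry between open and closed vertices. One should not expect Theorem~\ref{thm:separation} to hold for $p>1/2$, where the triangular lattice is supercritical. The comparison with percolation is wasteful, however, as the symmetric difference of two independent sets induces a bipartite graph.

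\begin{conj}
There is $\lambda_0>1$ such that the Glauber dynamics of the hard-core model mixes in polynomial time on all planar graphs for each $0<\lambda\le\lambda_0$.
\end{conj}

\subsection{The exponent}
The constant $C$ in Theorem~\ref{thm:hard-core} is enormous, owing to the use of Ramsey's theorem in Lemma~\ref{lem:likely}. In their range $\lambda\le1/1443$, Guo and Zhang~\cite{GZ26} prove the much better lower bound $1/(2n)$ on the spectral gap.

\begin{ques}
Is the spectral gap at $\lambda=1$ at least $c/n$ on all planar graphs, for an absolute constant $c>0$?
\end{ques}

\subsection{Stronger forms of separation}
We do not know whether the auxiliary set $A$ can be dispensed with, that is, whether Proposition~\ref{prop:small p} holds as stated with $p=1/2$. Our proof also gives no information on the position of the separated sets in a circle packing of the graph. For this reason it does not settle the conjectures of~\cite{P20} on percolation on circle packings with $p\le1/2$.

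\subsection{Other classes of graphs}
Planarity enters the proof of Theorem~\ref{thm:spin} only through Theorem~\ref{thm:separation}. The same deduction applies to any class which is closed under deleting vertices and satisfies the conclusion of that theorem. Does the conclusion hold for graphs of bounded genus, or for graphs excluding a fixed minor?

\end{document}
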